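# Convergence to equilibrium through bubbling for planar nematic liquid crystal flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the simplified Ericksen–Leslie system in two dimensions with the exact constraint $|d|=1$, a decaying external force and time-dependent anchoring. Energy may concentrate as $t\to\infty$. We prove that the solution nevertheless converges to a single equilibrium at an algebraic rate, whatever its energy and however many bubbles form. This holds for periodic, Neumann and asymptotically uniform Dirichlet conditions. It also holds for general Dirichlet data if no energy concentrates on the boundary. The proof rests on a Łojasiewicz–Simon inequality with a power exponent that is valid near every bubble tree, for maps from any closed surface into a sphere or an irreducible compact symmetric space.

## 1. Introduction

This paper concerns the system

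$$v_t+v\cdot\nabla v-\nu\Delta v+\nabla\pi=-\nabla\cdot(\nabla d\odot\nabla d)+g(t),\tag{1.1}$$
$$\nabla\cdot v=0,\tag{1.2}$$
$$d_t+v\cdot\nabla d=\Delta d+|\nabla d|^2d\tag{1.3}$$

in $\Omega\times\mathbb R^+$. The unknowns are the velocity $v\in\mathbb R^2$, the pressure $\pi$ and the director $d\in S^2$. The viscosity $\nu$ is positive, $g$ is an external force, and $(\nabla d\odot\nabla d)_{ij}=\partial_id\cdot\partial_jd$. We use one of three settings:

- **(D)** $\Omega\subset\mathbb R^2$ is a smooth bounded domain, and $v=0$, $d=h(x,t)$ on $\Gamma=\partial\Omega$.
- **(N)** $\Omega$ is as in (D), and $v=0$, $\partial_nd=0$ on $\Gamma$.
- **(P)** $\Omega$ is a flat torus, and $v$ and $g$ have mean zero.

When the constraint is replaced by a Ginzburg–Landau potential [LL], the long-time behavior is well understood. Wu [Wu] proved convergence to a single equilibrium. Grasselli and Wu [GW] extended this, with an algebraic rate, to asymptotically stabilizing $g$ and $h$. Both proofs combine precompactness of trajectories in $H^1$ with Simon's inequality [S] near one equilibrium.

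Under the exact constraint, precompactness fails. Lin, Lin and Wang [LLW] and Hong [H] constructed global solutions with finitely many singular times. Along some sequence $t_n\to\infty$, the solution of [LLW] converges to a harmonic map together with finitely many bubbles. Lin and Wang [LW2, Section 2] ask whether the limit is unique. A partial result on $S^2$ is given in [WX].

The same difficulty arises for the harmonic map flow. Topping [T1, T2] proved Łojasiewicz inequalities for maps $S^2\to S^2$ near restricted classes of bubble trees, and showed that convergence can fail for smooth targets. Waldron [Wa] treated maps $S^2\to S^2$ with a nonconstant body map. Rupflin [R1, R2] treated analytic targets near certain trees with one bubble. For finite-time singularities, see [RWW].

We prove that
$$|E(u)-E_*|^{1-\theta}\le C\|\tau(u)\|_{L^2}$$
near every energy level $E_*$, on every closed surface, with no restriction on the bubble tree (Theorem 3.1). Here $E$ is the Dirichlet energy and $\tau$ is the tension field. We deduce that solutions of (1.1)–(1.3) have a unique limit and approach it at a rate of the same form as in [GW] (Theorems 4.1 and 4.2). One case of the question in [LW2] remains open: nonconstant limiting anchoring with energy concentrating on $\Gamma$.

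The proof has three main ingredients. First, harmonic maps on a neck of length $T$ can be built by the loop group method of [U, DPW]. They depend analytically on their boundary values and on $e^{-T}$, $1/T$ and $Te^{-T}$. Traizet [Tr] used a related description of necks to glue surfaces of constant mean curvature. Second, a reduction in the spirit of [S, MRS] leaves finitely many variables, but the reduced energy contains logarithms of the bubble scales. Third, these logarithms always multiply the holonomy of a loop of connections around a neck. Each neck bounds a disc, so this holonomy is controlled by the tension. The almost critical points are therefore described by an analytic function, which yields a power exponent.

Section 2 collects the a priori estimates. Section 3 proves the inequality, and Section 4 applies it to the flow. The neck construction is carried out in Section 5.

## 2. Preliminaries: solutions and a priori estimates

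We write $\|\cdot\|$ for the $L^2$ norm and $E(u)=\frac12\int|\nabla u|^2$. For the director, $\tau(d)=\Delta d+|\nabla d|^2d$. We assume that, for some $\gamma>0$,
$$\|g(t)\|^2+\|h_t(t)\|_{C^3(\Gamma)}\le C(1+t)^{-2-\gamma},\qquad h(0)\in C^3(\Gamma,S^2).\tag{H}$$
The conditions on $h$ apply only in case (D). They give $\|h(t)-h_\infty\|_{C^3}\le C(1+t)^{-1-\gamma}$ for some $h_\infty$.

We call a weak solution *eventually regular* if, for some $t_0$,
$$(v,d)\in L^\infty_{loc}([t_0,\infty);L^2\times H^1)\cap L^2_{loc}([t_0,\infty);H^1\times H^2).$$
The solutions of [LLW] have this property, as do all global strong solutions. It does not exclude bubbling as $t\to\infty$. In this section the solution is eventually regular and $t\ge t_0$. Set
$$\mathcal E=\tfrac12\|v\|^2+E(d),\qquad \mathcal D=\|\nabla v\|+\|\tau(d)\|+(1+t)^{-1-\gamma/2}.$$

**Lemma 2.1.** *The energy $\mathcal E(t)$ has a finite limit $E_*$. For large $M$, the function $\Phi=\mathcal E-E_*+M(1+t)^{-1-\gamma}$ is positive and satisfies*
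$$\Phi'\le-c\,\mathcal D^2.\tag{2.1}$$

*Proof.* Since $v,\nabla d\in L^4_{loc}(L^4)$, we may test the equations with $v$ and $\tau(d)$. This gives
$$\mathcal E'+\nu\|\nabla v\|^2+\|\tau(d)\|^2=(g,v)+\int_\Gamma\partial_nd\cdot h_t,$$
with the last term present only in case (D). Extend $W=h\times h_t$ to $\Omega$ with $\|W\|_{C^1}\le C\|h_t\|_{C^3}$. As $h_t=W\times h$, the boundary term equals
$$\int_\Omega\tau(d)\cdot(W\times d)+\partial_id\cdot(\partial_iW\times d).$$
Hence $\mathcal E'+c\mathcal D^2\le C(1+t)^{-2-\gamma}(1+\mathcal E)$. By Gronwall's lemma $\mathcal E$ is bounded, and the assertions follow. ∎

**Lemma 2.2.** *For $t\ge t_0+1$ we have $\|v(t)\|^2\le C\Phi(t-1)$.*

*Proof.* The velocity solves the Stokes system with force $F=g-v\cdot\nabla v-(\nabla d)^T\tau(d)$, and $\|F\|_{L^1}\le C\mathcal D$. Let $v_j$, $j\ge0$, be the spectral projection of $v$ onto the Stokes eigenvalues in $[4^j\lambda_1,4^{j+1}\lambda_1)$, where $\lambda_1$ is the first eigenvalue. Agmon's inequality gives $\|v_j\|_{L^\infty}\le C2^j\|v_j\|$. Testing with $v_j$, we get
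$$\|v_j(t)\|\le\|v_j(s)\|+C\int_s^t2^je^{-c4^j(t-t')}\mathcal D(t')\,dt'.$$
The kernels with indices $j$ and $l$ have scalar product at most $C2^{-|j-l|}$ in $L^2(0,\infty)$. By Schur's test,
$$\|v(t)\|^2\le2\|v(s)\|^2+C\int_s^t\mathcal D^2.$$
Average over $s\in(t-1,t)$ and use (2.1). ∎

Now let $\Sigma$ be a compact connected oriented Riemannian surface and $N$ a closed manifold. If $\partial\Sigma\ne\emptyset$, fix $h\in C^3(\partial\Sigma,N)$ and a neighborhood $U$ of $\partial\Sigma$. We call $u\in H^2(\Sigma,N)$ *admissible* if
$$u|_{\partial\Sigma}=h,\qquad E(u;U)\le\varepsilon_0.$$
The constant $\varepsilon_0=\varepsilon_0(\Sigma,N)>0$ is that of the standard small-energy estimate, which bounds $u$ in $H^2$ near $\partial\Sigma$ in terms of $\|\tau(u)\|$. If $\Sigma$ is closed, every $H^2$ map is admissible.

We use the bubble tree theorem of [DT, QT, LW1] in the following form. As in [P], constant components are inserted where bubbles separate.

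**Lemma 2.3.** *Let $u_n$ be admissible, with bounded energy and $\|\tau(u_n)\|\to0$. Along a subsequence there are a finite rooted tree and harmonic maps $\omega_i:\Sigma_i\to N$ indexed by its vertices. Here $\Sigma_0=\Sigma$ for the root, and $\Sigma_i=\mathbb C\cup\{\infty\}$ otherwise. There are also centers $x_i=x_{i,n}$ and scales $\ell_i=\ell_{i,n}$ in isothermal charts, with $x_0=0$ and $\ell_0=1$, such that:*

1. *If $j$ is a child of $i$, then $\ell_j/\ell_i\to0$ and $a_{j,n}=(x_j-x_i)/\ell_i\to a_j^0$. Different children of $i$ give different interior points $a_j^0$.*
2. *$u_n(x_i+\ell_i\,\cdot)\to\omega_i$ in $H^2_{loc}$ away from the nodes, that is, the points $a_j^0$ and $\infty$.*
3. *The energy and the oscillation of $u_n$ on $\{\ell_j/r\le|x-x_j|\le r\ell_i\}$ tend to zero as $n\to\infty$ and then $r\to0$.*

In particular, $o_j:=\omega_j(\infty)=\omega_i(a_j^0)$.

Let $G=U(k)$ and $\mathfrak g=\mathfrak u(k)$, with $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}X^*Y$. For maps into $G$,
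$$\tau(u)\,dA=u\,d{*}(u^{-1}du).$$

**Lemma 2.4.** *Let $u,z\in H^2(\Sigma,G)$ agree on $\partial\Sigma$, and put $w=u-z$. Then, with $C=C(k)$,*
$$\int|\nabla w|^2\le\int|\tau(u)-\tau(z)||w|+C\int(|\nabla u|^2+|\nabla z|^2)|w|^2,\tag{2.2}$$
$$|E(u)-E(z)|\le\frac12\int|\nabla w|^2+\int|\tau(z)||w|+C\int|\nabla z|^2|w|^2.\tag{2.3}$$

*Proof.* The vector $\Delta u-\tau(u)$ is normal to $G$ at $u$ and is bounded by $C|\nabla u|^2$. The normal part of $w$ at $u$ is bounded by $C|w|^2$. The same statements hold at $z$. Now integrate by parts. ∎

Inequality (2.2) also holds for $C^1$ harmonic maps. Together with Poincaré's inequality, it gives the following fact.

**(U)** On the unit disc and on $[0,1]\times S^1$, harmonic maps with sufficiently small gradient are determined by their boundary values.

The same is true of Jacobi fields along such maps, as one sees by testing the Jacobi equation with the field.

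## 3. A Łojasiewicz–Simon type inequality near bubble trees

**Theorem 3.1.** *Suppose that $N$ has a totally geodesic homothetic immersion into some $U(k)$. For every $E_*\ge0$ there are $\theta\in(0,\frac12)$ and $\varepsilon,C>0$ such that*
$$|E(u)-E_*|^{1-\theta}\le C\|\tau(u)\|\tag{3.1}$$
*for all admissible $u$ with $|E(u)-E_*|<\varepsilon$.*

**Remark 3.1.** Spheres satisfy the hypothesis through $d\mapsto I-2d\otimes d$. Irreducible compact symmetric spaces satisfy it through the Cartan immersion. Such an immersion changes the energy and the norm of the tension by constant factors, so it suffices to treat $N=G$.

**Corollary 3.1.** *Let $\Omega$ be a smooth bounded planar domain. Inequality (3.1) holds, with no condition on the energy near $\Gamma$, for maps $d\in H^2(\Omega,S^2)$ with $\partial_nd=0$ on $\Gamma$. It also holds for maps equal to a constant $e$ on $\Gamma$.*

*Proof.* Give the double of $\Omega$ a smooth symmetric conformal metric. In the first case extend $d$ evenly. In the second case extend it by $2(d\cdot e)e-d$, noting that $e\cdot\partial_nd=d\cdot\partial_nd=0$ on $\Gamma$. The extension is in $H^2$, has twice the energy, and has comparable tension. ∎

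To describe the necks, let $\Lambda=H^1(S^1;\mathbb C^{k\times k})$ be the Banach algebra of loops in a variable $\zeta$. For a map $z$ into $G$, split $\alpha=z^{-1}dz=\alpha'+\alpha''$ into its $(1,0)$ and $(0,1)$ parts. Define the $\Lambda$-valued connection form
$$\alpha_\zeta=\tfrac12(1-\zeta^{-1})\alpha'+\tfrac12(1-\zeta)\alpha''.$$
Since $d\alpha+\alpha\wedge\alpha=0$, its curvature is
$$d\alpha_\zeta+\alpha_\zeta\wedge\alpha_\zeta=\tfrac i4(\zeta-\zeta^{-1})\,d{*}\alpha.\tag{3.2}$$
Let $\mathcal W\supset C^2$ be the space of $\mathfrak g$-valued functions on $S^1$ with $\sum(1+|n|)|\hat X_n|<\infty$. Put
$$\mu(T)=(e^{-T},\,1/T,\,Te^{-T}),\qquad\mu(\infty)=0.$$
The next result is proved in Section 5.

**Proposition 3.1.** *For small $X=(X_0,X_1)\in\mathcal W^2$ and small $\mu=(\lambda,\mu',\mu'')\in\mathbb R^3$ there are*
$$Z^0,Z^1\in C^1([0,2]\times S^1,G)\cap C^3([\tfrac12,2]\times S^1),\quad b\in\mathfrak g,\quad R\in\Lambda,\quad\Theta\in\mathbb R,$$
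*depending real-analytically on $(X,\mu)$, with $Z^i(0,\cdot)=e^{X_i}$ and $|b|\le C\|X\|$. They have the following properties.*

*(i) Their derivatives in $\mu'$ are $O(|b|)$, and their derivatives in $\mu''$ are $O(\|R\|)$.*

*(ii) If $\mu=\mu(T)$ with $T<\infty$, there is a harmonic map $Z$ on $[0,T]\times S^1$, differentiable in $(X,T)$, with $Z(s,\phi)=Z^0(s,\phi)$ and $Z(T-s,\phi)=Z^1(s,\phi)$ for $s\le2$. It satisfies*
$$|Z-I|\le C\|X\|,\qquad|\nabla Z|\le C|b|/T+C\|X\|(e^{-s}+e^{s-T}),\tag{3.3}$$
$$\mathcal H:=\frac12\int_{S^1}(|Z_\phi|^2-|Z_s|^2)\,d\phi=-16\pi\frac{|b|^2}{T^2}+\lambda\Theta\quad\text{for every }s.\tag{3.4}$$

*(iii) The holonomy $\mathsf M$ of $\alpha_\zeta$ around either end of $Z$ satisfies*
$$C^{-1}\|\mathsf M-I\|_\Lambda\le|b|/T+\lambda\|R\|\le C\|\mathsf M-I\|_\Lambda.$$

*(iv) If $\mu=0$, then $Z^0$ and $Z^1$ extend to harmonic maps of the unit disc, in the coordinates $e^{-s-i\phi}$ and $e^{-s+i\phi}$ respectively. These maps depend analytically on $X$ in $C^1$, and their gradients are at most $C\|X\|$. If $E(Z)$ at $T=\infty$ denotes the sum of their energies, then $E(Z)$ is continuous in $(X,T)$ up to $T=\infty$.*

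Suppose that Theorem 3.1 fails. Then there are admissible maps $u_n$ with
$$0<s_n:=|E(u_n)-E_*|\to0,\qquad\|\tau(u_n)\|\le\delta_n:=s_n^{1-1/n}.$$
We obtain a contradiction by showing that, along a subsequence,
$$s_n\le C\delta_n^{1+\kappa}\quad\text{for some }\kappa>0.\tag{3.5}$$
Fix the tree given by Lemma 2.3.

### 3.1. A finite-dimensional family of maps

The Jacobi operator of $\omega_i$ is
$$L_iY=d{*}(dY+[\omega_i^{-1}d\omega_i,Y]).$$
It is symmetric and elliptic on $\mathfrak g$-valued functions on $\Sigma_i$ that vanish on $\partial\Sigma$. Let $\{J_l\}$ be the union of bases of the kernels of the $L_i$. Put $\psi_l=\chi J_l\,dA$, where $\chi$ is a cutoff vanishing near the nodes. We choose $\chi$ so close to $1$ in $L^1$ that the matrix $\int\langle J_l,\psi_{l'}\rangle$ is positive definite. Pairing with the $J_l$ shows that
$$L_iY=\sum_l\beta_l\psi_l\ \text{ on every }\Sigma_i,\quad\int\langle Y,\psi_l\rangle=0\ \text{ for all }l\quad\Longrightarrow\quad\beta=0,\ Y=0.\tag{3.6}$$

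Let $K_i$ be $\Sigma_i$ minus the discs $|y-a_j^0|<r$ and, if $i\ne0$, minus $|y|>1/r$. On these discs we use the coordinates $y-a_j^0=re^{-s-i\phi}$ and $y=r^{-1}e^{s-i\phi}$. Let $K_i^+$ be $K_i$ together with the collars $0\le s\le1$.

Fix a small $\varepsilon_1=\varepsilon_1(k)$. We choose $r$ so small that:

- the discs miss the supports of the $\psi_l$;
- on the discs, the maps $\omega_i$ are $\varepsilon_1$-close to the node values in $C^2$, in these coordinates;
- the oscillations in Lemma 2.3(3) are less than $\varepsilon_1$ for large $n$.

For $a$ near $a^0$, let $\varphi_a=\mathrm{id}+\sum_j\chi_j(a_j-a_j^0)$. Here $\chi_j$ is a cutoff equal to $1$ near the disc around $a_j^0$ and vanishing near the other discs and near $\partial\Sigma$. The pulled-back Hodge star $*_a$ is analytic in $a$ and is standard on the discs.

For each child $j$ of $i$, join $(K_i,*_a)$ to $(K_j,*_a)$ by a cylinder of length $T_j$. If $T_j=\infty$, cap both circles with discs instead. For $a=a_n$ and $T_{j,n}=\log(r^2\ell_i/\ell_j)$, the maps $y\mapsto x_i+\ell_i\varphi_a(y)$ identify the resulting surface conformally with $\Sigma$.

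Given $q=(p,a)$ and $\mu=(\mu_j)$, we seek numbers $\beta_l$ and maps $z_i=\omega_ie^{Y_i}$, with $Y_i\in C^{2,1/2}(K_i^+,\mathfrak g)$ vanishing on $\partial\Sigma$, such that
$$\begin{cases}d{*_a}(z_i^{-1}dz_i)=\sum_l\beta_l\psi_l&\text{in }K_i^+,\\ \int\langle Y,\psi_l\rangle=p_l&\text{for all }l,\\ z_i=o_jZ^0(X_j,\mu_j),\quad z_j=o_jZ^1(X_j,\mu_j)&\text{on }\{s=1\}.\end{cases}\tag{3.7}$$
Here $X_j=(\log o_j^{-1}z_i,\ \log o_j^{-1}z_j)|_{s=0}$. Let $B$ be the gradient in $a$ of $\sum_iE(z_i;K_i,*_a)$ with the maps $z_i$ held fixed. Write
$$\Xi=\big(Y,\beta,B,(b_j,R_j,\Theta_j)_j\big).$$

**Lemma 3.1.** *Near $q_*=(0,a^0)$ and $\mu=0$, system (3.7) has a unique small solution. The tuple $\Xi$ is analytic in $(q,\mu)$, and*
$$|\partial_{\mu_j'}\Xi|\le C|b_j|,\qquad|\partial_{\mu_j''}\Xi|\le C\|R_j\|.\tag{3.8}$$
*If $\mu_j=\mu(T_j)$ for all $j$, the maps $z_i$ and the necks form a $C^2$ map $z$ on the glued surface, with $d{*}(z^{-1}dz)=\sum\beta_l\psi_l$. Its energy $\mathcal F(q,T)$ is continuous up to $T_j=\infty$, and*
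$$|d\mathcal F|\le C(|\beta|+|B|)|dq|+C\sum_{T_j<\infty}\Big(\frac{|b_j|^2+|\beta||b_j|}{T_j^2}+\lambda_j|\Theta_j|+|\beta|T_j\lambda_j\Big)|dT_j|.\tag{3.9}$$

*Proof.* We write the last line of (3.7) using logarithms, so that (3.7) is an analytic equation between Banach spaces. By (U) and Proposition 3.1(iv), $(Y,\beta)=0$ is a solution at $(q_*,0)$. The linearization there is
$$(Y,\beta)\mapsto\Big(L_iY-\sum\beta_l\psi_l,\ \int\langle Y,\psi_l\rangle,\ (Y-\mathcal KY)|_{s=1}\Big).$$
Here $\mathcal KY$ is the Jacobi field on each removed disc with boundary values $Y|_{s=0}$. Its trace on $\{s=1\}$ is bounded in $C^3$, so this term is compact. The linearization is therefore Fredholm of index zero.

An element of its kernel equals $\mathcal KY$ on the collars by (U). It thus extends to $\Sigma_i$, and it vanishes by (3.6). The implicit function theorem now gives the solution. Implicit differentiation and Proposition 3.1(i) give (3.8).

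For $\mu_j=\mu(T_j)$, the maps $z_i$ agree with the necks on the collars by (U). This defines $z$, and Proposition 3.1(iv) gives the continuity of $\mathcal F$.

To differentiate $\mathcal F$, identify necks of nearby lengths by stretching their middle parts. The first variation formula gives
$$d\mathcal F=B\cdot da+\sum_j\mathcal H_j\,dT_j-\sum_l\beta_l\int\langle\psi_l,z^{-1}\dot z\rangle,$$
where $\dot z$ is the variation of $z$. By (3.8),
$$|\partial_{T_j}\Xi|\le C(|b_j|T_j^{-2}+T_j\lambda_j).\tag{3.10}$$
Together with (3.4), this proves (3.9). ∎

### 3.2. Comparison with the sequence

Regard $u_n$ as a map on the glued surface. Set
$$p_{n,l}=\int\langle\log(\omega_i^{-1}u_n),\psi_l\rangle,\qquad q_n=(p_n,a_n),$$
so that $q_n\to q_*$. Let $z$ be the map of Lemma 3.1 at $(q_n,T_n)$, and put $w=u_n-z$. We often omit the index $n$.

**Lemma 3.2.** *For large $n$,*
$$\|\nabla w\|+|\beta|\le C\delta,\qquad|E(u_n)-\mathcal F(q_n,T_n)|\le C\delta^2.$$

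*Proof.* Put $\|w\|_K^2=\sum_i\|w\|^2_{L^2(K_i^+)}$. For large $n$ we have $\|w\|_{L^\infty}\le C(k)\varepsilon_1$. On a neck,
$$\int_{S^1}|w(s,\cdot)|^2\le C\|w\|_K^2+C(1+s)\|\nabla w\|^2_{L^2(\mathrm{neck})},$$
and the same holds with $T-s$ in place of $s$. By (3.3), it follows that
$$\int|\nabla z|^2|w|^2\le C(k)\varepsilon_1^2\|\nabla w\|^2+C\|w\|_K^2.\tag{3.11}$$
Poincaré's inequality on $\Sigma$ gives $\|w\|\le C(\|\nabla w\|+\|w\|_K)$. Insert these bounds in (2.2), use $|\nabla u_n|\le|\nabla z|+|\nabla w|$, and absorb the terms containing $\varepsilon_1$. We obtain
$$\|\nabla w\|\le C(\delta+M_n),\qquad M_n:=|\beta|+\|w\|_K\to0.$$

Suppose that $M_n/\delta_n\to\infty$ along a subsequence. We may assume that $\beta/M_n\to\bar\beta$ and that $w/M_n\rightharpoonup W$ in $H^1_{loc}$ on each punctured $\Sigma_i$. Then $\nabla W\in L^2$ and $|\bar\beta|+\|W\|_K=1$. We have
$$u_n^*w+w^*z=0,\qquad d{*}(u_n^*dw+w^*dz)=u_n^{-1}\tau(u_n)\,dA-\sum\beta_l\psi_l.$$
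Locally, $u_n\to\omega_i$ uniformly and $z\to\omega_i$ in $H^1$. Dividing by $M_n$ and passing to the limit, we find that $W=\omega_iY$, where $Y$ is $\mathfrak g$-valued and
$$L_iY=-\sum\bar\beta_l\psi_l.$$
This equation holds across the nodes, because points have zero capacity. The choice of $p_n$ gives $\int\langle Y,\psi_l\rangle=0$. Hence $\bar\beta=0$ and $W=0$ by (3.6), a contradiction.

Thus $M_n\le C\delta$. The energy estimate follows from (2.3) and (3.11). ∎

**Lemma 3.3.** *At $(q_n,T_n)$, for large $n$ and every $j$,*
$$|B|\le C\delta,\qquad|\mathcal H_j|\le C\big(\delta\lambda_j^{1/3}+\delta|b_j|T_j^{-3/2}+\delta^2T_j^{-1}\big),\tag{3.12}$$
$$|b_j|/T_j+\lambda_j\|R_j\|\le C\delta.\tag{3.13}$$

*Proof.* Deforming $\Sigma$ along a vector field $V$ changes $E(u_n)$ at the rate $\pm\int\langle\tau(u_n),V\cdot\nabla u_n\rangle$. This rate is at most $C\delta\|V\|_{L^\infty}$.

Each component of $B$, evaluated on $u_n$ instead of $z$, is such a rate. The corresponding field is bounded, and it is a translation inside the disc concerned. Replacing $u_n$ by $z$ costs at most $C\|\nabla w\|$. Hence $|B|\le C\delta$.

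On the neck $j$, choose $\eta(s)$ equal to $0$ for $s\le T/3$ and to $1$ for $s\ge2T/3$, with $|\eta'|\le C/T$. The field $\eta\,\partial_s$ extends to the inner disc as a dilation, and its size on $\Sigma$ is at most $Ce^{-T/3}$. Therefore
$$\Big|\int\eta'\big(|\partial_\phi u_n|^2-|\partial_su_n|^2\big)\Big|\le C\delta\lambda^{1/3}.$$
For $z$ the same integral equals $2\mathcal H_j$. By (3.3), the $L^2$ norm of $\nabla z$ on the middle third of the neck is at most $C(|b|T^{-1/2}+\lambda^{1/3})$. Lemma 3.2 now gives (3.12).

For $j\ne0$, the piece $K_j$ is a disc with holes, and $|\nabla z|\le C$ on it. Parallel transports of $\alpha_\zeta$ along paths of bounded length in $K_j$ are therefore bounded in $\Lambda$. Deform the outer circle of $K_j$ into the product of loops around the holes. The derivative of the holonomy along this deformation is an integral of the curvature, multiplied by such transports. By (3.2), the curvature is $O(|\beta|)$. Thus
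$$\|\mathsf M_{\rm outer}-I\|_\Lambda\le C|\beta|+C\sum_{\rm holes}\|\mathsf M_{\rm hole}-I\|_\Lambda.$$
Proposition 3.1(iii) and induction from the leaves of the tree give (3.13). ∎

### 3.3. Proof of Theorem 3.1

Pass to a subsequence so that, for each $j$, the ratio $T_{j,n}/\log(1/\delta_n)$ either tends to infinity or stays bounded. Call the neck *long* in the first case and *short* in the second. Fix an even integer $m\ge4$ such that $\lambda_j\ge\delta^m$ for all short necks.

**Step 1. Removal of the long necks.** For a long neck, $T\lambda^{1/3}\le\delta^2$ when $n$ is large. By (3.4) and (3.12),
$$\frac{|b|^2}T\le C\big(T\lambda^{1/3}+\delta|b|T^{-1/2}+\delta^2\big),$$
and so $|b_j|\le C\delta\sqrt{T_{j,n}}$.

Let $T_j$ increase to $\infty$, keeping the other parameters fixed. By (3.10) and Gronwall's lemma, this bound on $b_j$ persists and $\Xi$ changes by at most $C\delta$. By (3.9), $\mathcal F$ changes by at most $C\delta^2$. We do this for each long neck in turn. From now on, these necks have $T_j=\infty$.

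For the short necks write $\lambda_j=\rho_j^m$. We regard $\mathcal F$ and $\Xi$ as continuous functions of $y=(q,\rho)$ near $y_*=(q_*,0)$, where $\rho_j$ may have either sign. The sequence gives points $y_n\to y_*$ with $\rho_{j,n}\ge\delta_n$ and
$$|E(u_n)-\mathcal F(y_n)|\le C\delta_n^2.\tag{3.14}$$
In particular, $\mathcal F(y_*)=E_*$. Define $\mathcal N\ge0$ by
$$\mathcal N^2=|\beta|^2+|B|^2+\sum_{j\ \rm short}\big(|b_j|^2+\lambda_j^2\|R_j\|^2+\rho_j^{2m-2}\Theta_j^2\big).$$
Before the long necks were removed, (3.4), (3.12) and (3.13) gave
$$\lambda_j|\Theta_j|\le C(\delta\lambda_j^{1/3}+\delta^2)\le C\delta\rho_j$$
for each short neck. The removal changes $\Xi$ only by $O(\delta)$. With $\mathrm L(t)=t\log(1/t)$, we conclude that
$$\mathcal N(y_n)\le C\,\mathrm L(\delta_n).\tag{3.15}$$
In particular, $\mathcal N(y_*)=0$.

**Step 2. Removal of the logarithms.** Let $\mathcal N_0(y)$ be given by the same formula as $\mathcal N$, but with $\Xi$ evaluated at $\mu_j=(\lambda_j,0,0)$ for the short necks. The norm of $\Lambda$ is a Hilbert norm, so $\mathcal N_0^2$ is real-analytic in $y$. We claim that near $y_*$
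$$\mathcal N\le C\,\mathrm L(\mathcal N_0),\qquad\mathcal N_0\le C\,\mathrm L(\mathcal N).\tag{3.16}$$

Consider the segment $\mu_j(t)=(\lambda_j,\,t/T_j,\,tT_j\lambda_j)$, $0\le t\le1$, and along it the quantity
$$\Upsilon(t)=\sum_{j\ \rm short}\big(|b_j|/T_j+T_j\lambda_j\|R_j\|\big).$$
By (3.8), $|\partial_t\Xi|\le C\Upsilon$, and hence $|\Upsilon'|\le C\Upsilon$. Therefore
$$|\mathcal N-\mathcal N_0|\le C\min\{\Upsilon(0),\Upsilon(1)\}.$$
At $t=1$ we have $T_j\lambda_j\|R_j\|\le CT_j\min\{\lambda_j,\mathcal N\}\le C\,\mathrm L(\mathcal N)$. The same estimate holds at $t=0$ with $\mathcal N_0$. This proves (3.16).

Since $|dT_j|=m|d\rho_j|/|\rho_j|$, inequalities (3.9) and (3.16) give
$$|d\mathcal F|\le C\,\mathrm L(\mathcal N_0)|dy|+C\,\mathrm L(\mathcal N_0)^2\sum_j\frac{|d\rho_j|}{|\rho_j|}.\tag{3.17}$$
This holds along any arc on which each $\rho_j$ is either nowhere zero or identically zero. The terms with $\rho_j\equiv0$ are omitted.

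**Step 3. Integration.** If $\mathcal N_0\equiv0$, then $\mathcal F$ is constant by (3.17), and (3.5) follows from (3.14).

Otherwise we use Hironaka's theorem [BM, Section 4]. It provides a proper analytic map $\varpi$ from a manifold onto a neighborhood of $y_*$ such that $(\mathcal N_0^2\prod_j\rho_j)\circ\varpi$ is locally a monomial times a nonvanishing function. Each factor then has the same form. Cover $\varpi^{-1}(y_*)$ by finitely many small coordinate cubes centered on it. Their images cover a neighborhood of $y_*$.

In one such cube, let $x^\alpha$ be the monomial of $\mathcal N_0^2$. Here $\alpha\ne0$, because $\mathcal N_0(y_*)=0$. The zero set of $\mathcal N_0$ is a union of coordinate hyperplanes. Applying (3.17) on segments to the center shows that $\mathcal F=E_*$ on this set.

Now let $y=\varpi(x)$, with all $\rho_j\ne0$. Among the indices with $\alpha_i>0$, choose one for which $|x_i|$ is least. Then $|x_i|\le C\mathcal N_0(y)^{2/|\alpha|}$. Replace $x_i$ by $tx_i$, $0<t\le1$. Along this path,
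$$\mathcal N_0\le C\mathcal N_0(y)\sqrt t,\qquad|\dot y|\le C|x_i|,\qquad|\dot\rho_j|/|\rho_j|\le C/t.$$
Integration of (3.17) gives
$$|\mathcal F(y)-E_*|\le C\,\mathrm L(\mathcal N_0)\,\mathcal N_0^{2/|\alpha|}+C\,\mathrm L(\mathcal N_0)^2\le C\mathcal N_0(y)^{1+2\kappa}$$
for some $\kappa\in(0,\frac12)$.

By (3.15) and (3.16), $\mathcal N_0(y_n)\le C\delta_n\log^2(1/\delta_n)$. Together with (3.14), this proves (3.5), and with it Theorem 3.1. ∎

## 4. Long-time behavior

Let $(v,d)$ be an eventually regular solution, and assume (H). In case (D) with $h_\infty$ nonconstant, we also assume that
$$\limsup_{t\to\infty}E(d(t);U)<\varepsilon_0\quad\text{for some neighborhood }U\text{ of }\Gamma.\tag{C}$$
This holds whenever no energy concentrates on $\Gamma$. We impose no restriction on the total energy or on bubbling in the interior.

### 4.1. Convergence to equilibrium

**Theorem 4.1.** *Under these assumptions there is a harmonic map $d_\infty$, satisfying the limiting boundary condition, such that as $t\to\infty$:*

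- *$v(t)\to0$ in $L^2$;*
- *$d(t)\to d_\infty$ weakly in $H^1$ and strongly in $L^p$ for every $p<\infty$.*

*Proof.* By Lemmas 2.1 and 2.2, $\|v(t)\|\to0$ and $E(d(t))\to E_*$.

In cases (N) and (P), put $\tilde d=d$. In case (D), for large $t$, write the rotation about $h\times h_\infty$ that takes $h(t)$ to $h_\infty$ as $e^W$. Extend the skew matrix $W$ to $\Omega$ with $\|W\|_{C^2}\le C(1+t)^{-1-\gamma}$, and put $\tilde d=e^Wd$. Then $\tilde d=h_\infty$ on $\Gamma$, and
$$|E(\tilde d)-E(d)|\le C(1+t)^{-1-\gamma},\qquad\|\tau(\tilde d)\|\le C\mathcal D.$$
If (C) holds, then $\tilde d$ is admissible for almost every large $t$. In every case, therefore, Theorem 3.1 or Corollary 3.1 applies to $\tilde d$.

Let $\theta$ be the resulting exponent, and set
$$\theta'=\min\Big\{\theta,\ \frac\gamma{2(1+\gamma)}\Big\}.\tag{4.1}$$
We follow the treatment of nonautonomous terms in [CJ, GW]. We have
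$$\Phi\le|E(\tilde d)-E_*|+\tfrac12\|v\|^2+C(1+t)^{-1-\gamma}.$$
Since $2(1-\theta')\ge1$ and $(1+\gamma)(1-\theta')\ge1+\gamma/2$, it follows that
$$\Phi^{1-\theta'}\le C\mathcal D\quad\text{for almost every large }t.\tag{4.2}$$
By (2.1), $-(\Phi^{\theta'})'\ge c\mathcal D$. Hence
$$\int_t^\infty\mathcal D\le C\Phi(t)^{\theta'}.\tag{4.3}$$

For $1\le q<2$, equation (1.3) gives
$$\|d_t\|_{L^q}\le C\|\tau(d)\|+\|v\|_{L^{2q/(2-q)}}\|\nabla d\|\le C\mathcal D.\tag{4.4}$$
So $d(t)$ converges in $L^q$ to a map $d_\infty$. The bounds in $H^1$ and $L^\infty$ give the stated modes of convergence.

Finally, choose $t_n\to\infty$ with $\mathcal D(t_n)\to0$. Lemma 2.3, applied to $\tilde d(t_n)$ or to its reflection, shows that $d_\infty$ is harmonic and satisfies the boundary condition. ∎

### 4.2. Convergence rate

**Theorem 4.2.** *Under the same assumptions, let $\theta'$ be as in (4.1) and $1\le q<2$. Then, for all large $t$,*
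$$\|v(t)\|+\|d(t)-d_\infty\|_{L^q}\le C(1+t)^{-\frac{\theta'}{1-2\theta'}},\qquad|E(d(t))-E_*|\le C(1+t)^{-\frac1{1-2\theta'}}.$$

*Proof.* By (2.1) and (4.2), $\Phi'\le-c\Phi^{2(1-\theta')}$. Hence $\Phi\le C(1+t)^{-1/(1-2\theta')}$. Now apply Lemma 2.2, (4.3) and (4.4). The energy bound also uses $1/(1-2\theta')\le1+\gamma$. ∎

**Remark 4.1.** The same argument applies to Struwe's solution [St] of the harmonic map flow from any closed oriented surface into a target as in Theorem 3.1. It gives
$$\int_t^\infty\|u_t\|\le Ct^{-\theta/(1-2\theta)}.$$
For that flow the energy densities also converge as measures, because
$$\Big|\frac d{dt}\int\chi|\nabla u|^2\Big|\le C_\chi(\|u_t\|+\|u_t\|^2)$$
for smooth $\chi$. For the hydrodynamic flow we make no claim about the convergence of the concentration points.

## 5. Appendix: harmonic necks

We prove Proposition 3.1. Let $\Lambda^+\subset\Lambda$ consist of the loops without negative Fourier modes, and write $Y^*(\zeta)=Y(\zeta)^*$.

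**Step 1. Factorization.** As a real space,
$$\Lambda=\{Y:Y^*=-Y\}\oplus\{Y\in\Lambda^+:Y_0^*=Y_0\}.$$
By the inverse function theorem, every $\Psi$ near $I$ factors as $\Psi=\mathsf F(\Psi)\Psi_+$. Here $\mathsf F(\Psi)$ is a unitary loop, $\Psi_+^{\pm1}\in\Lambda^+$, and both factors are real-analytic in $\Psi$. Put
$$\mathcal U(\Psi)=\mathsf F(\Psi)(-1)\,\mathsf F(\Psi)(1)^{-1}\in G.$$
For a matrix $c$ and a loop $Y\in\Lambda^+$,
$$D\mathcal U(I)(\zeta^{-1}c+Y)=-2(c-c^*).\tag{5.1}$$
Since $\mathcal U$ is a convergent power series, composition with it is analytic near $I$ in $C^l$ norms and in the weighted Fourier norm of $\mathcal W$.

**Step 2. A Floquet problem.** Let $\mathcal A$ be the Banach algebra of series $P=\sum_{i,j\ge0}P_{ij}x^iy^j$ with $P_{ij}\in\Lambda$ and norm $\sum(1+|i-j|)\|P_{ij}\|$. Let $\Pi$ retain the terms with $i=j$, and let $D=y\partial_y-x\partial_x$. Consider a small potential
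$$\xi=K+\zeta^{-1}\big(f_0(x)+f_1(y)\big),\qquad K\in\zeta^{-1}\Lambda^+.$$
Here $f_0$ and $f_1$ are matrix power series with summable coefficients and no constant term. We solve
$$DP=P\xi-\Pi(P\xi)P,\qquad\Pi P=I.\tag{5.2}$$
If $\Pi P=I$, the right-hand side lies in $\ker\Pi$. Moreover, $D$ maps $\mathcal A\cap\ker\Pi$ isomorphically onto the summable series in $\ker\Pi$. The implicit function theorem therefore gives a solution $P$ that is analytic in $\xi$.

The difference $\Pi(P\xi)-K$ is a series in $xy$ without constant term. On $xy=\lambda$ we thus have
$$A:=\Pi(P\xi)=K+\lambda Q,$$
where $Q=O(\|\xi\|^2)$ is analytic in $(\xi,\lambda)$.

**Step 3. Closing conditions.** Let $Q_-$ be the sum of the modes of $Q$ of order at most $-2$. Put $\tilde Q=Q_-+Q_-^*$ and
$$R=\tilde Q-\tfrac12\big(\tilde Q(1)+\tilde Q(-1)\big)-\tfrac14\big(\tilde Q(1)-\tilde Q(-1)\big)(\zeta+\zeta^{-1}).$$
Then $R^*=R$, $R(\pm1)=0$ and $R-Q\in\zeta^{-1}\Lambda^+$. For small $b\in\mathfrak g$, solve
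$$K=\mu'(\zeta^{-1}-\zeta)b+\lambda(R-Q)$$
for $K$ by the implicit function theorem. This gives
$$A=\mu'(\zeta^{-1}-\zeta)b+\lambda R,\qquad A^*=A,\qquad A(\pm1)=0.$$
The $\zeta^{-1}$ coefficient of $R$ is Hermitian, whereas $b$ is skew-Hermitian. Hence $\|A\|$ is comparable to $|\mu'||b|+|\lambda|\|R\|$.

Put $\hat A=(\zeta^{-1}-\zeta)b+\mu''R$. Then $\hat A=TA$ when $\mu=\mu(T)$. For small $c\in\mathfrak g$, define
$$Z^0=e^c\,\mathcal U\big(e^{sA}P(e^{-s-i\phi},\lambda e^{s+i\phi})\big),\qquad Z^1=e^c\,\mathcal U\big(e^{\hat A-sA}P(\lambda e^{s-i\phi},e^{-s+i\phi})\big).$$
These are analytic in $(c,b,f_0,f_1,\mu)$, with values in the spaces stated in the proposition.

**Step 4. Boundary values.** Let $X_i=\log Z^i(0,\cdot)$. By (5.1), the linearization of $(c,b,f_0,f_1)\mapsto X$ at the origin, for $\mu=0$, is
$$X_0=c-2(\hat f_0-\hat f_0^*),\qquad X_1=c-4b-2(\hat f_1-\hat f_1^*).$$
Here $\hat f_0=(D^{-1}f_0)(e^{-i\phi})$ and $\hat f_1=(D^{-1}f_1)(e^{i\phi})$. This is an isomorphism onto $\mathcal W^2$. Thus $(c,b,f_0,f_1)$ is an analytic function of $(X,\mu)$. It vanishes at $X=0$, so it is $O(\|X\|)$.

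The parameters $\mu'$ and $\mu''$ enter the formulas only through the products $\mu'b$ and $\mu''R$. Implicit differentiation therefore gives (i). The same applies to $\Theta$, which is defined below.

**Step 5. Harmonicity.** Let $\mu=\mu(T)$, and put
$$\sigma=s+i\phi,\qquad x=e^{-\sigma},\qquad y=e^{\sigma-T}.$$
By (5.2), the holomorphic function $\mathsf G=e^{\sigma A}P(x,y)$ satisfies $\mathsf G_\sigma=\mathsf G\xi$. The loop $\Psi=e^{sA}P(x,y)$ is close to $I$ for $0\le s\le T$. Hence
$$\mathsf G=F\Psi_+,\qquad F=e^{i\phi A}\mathsf F(\Psi),$$
and $F$ is unitary because $A^*=A$. We have
$$F^{-1}F_\sigma=\Psi_+\xi\Psi_+^{-1}-(\partial_\sigma\Psi_+)\Psi_+^{-1}\in\zeta^{-1}\Lambda^+,\qquad F^{-1}F_{\bar\sigma}=-(\partial_{\bar\sigma}\Psi_+)\Psi_+^{-1}\in\Lambda^+.$$
Unitarity gives $(F^{-1}F_\sigma)^*=-F^{-1}F_{\bar\sigma}$. So the first expression has only the modes $-1,0$, and the second has only the modes $0,1$.

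Put $\hat F=F\,F(1)^{-1}$ and $Z=e^c\hat F(-1)$. Since $A(\pm1)=0$, we have $Z=e^c\,\mathcal U(\Psi)$. This map is periodic in $\phi$ and agrees with $Z^0$ and $Z^1$ near the ends. The form $\hat F^{-1}d\hat F$ vanishes at $\zeta=1$ and equals $Z^{-1}dZ$ at $\zeta=-1$. In view of its modes, it equals $\alpha_\zeta$. So $\alpha_\zeta$ is flat, and $Z$ is harmonic by (3.2).

The series $DP$ has no constant term, so $\|DP(x,y)\|\le C\|X\|(|x|+|y|)$. This gives (3.3).

Next, $Z^{-1}Z_\sigma$ is conjugate to $-2\xi_{-1}$, where $\xi_{-1}$ is the $\zeta^{-1}$ coefficient of $\xi$. Therefore
$$\mathcal H=8\int_{S^1}\operatorname{Re}\operatorname{tr}\xi_{-1}^2\,d\phi=16\pi\operatorname{Re}\Big(\operatorname{tr}K_{-1}^2+2\sum_{n\ge1}\lambda^n\operatorname{tr}(f_{0,n}f_{1,n})\Big).$$
Since $K_{-1}=\mu'b+\lambda(R-Q)_{-1}$, the right-hand side has the form $-16\pi\mu'^2|b|^2+\lambda\Theta$ with $\Theta$ analytic. This proves (ii).

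We also have $\hat F(\phi+2\pi)=e^{2\pi iA}\hat F(\phi)$, and $\hat F^{\pm1}$ are bounded in $\Lambda$ for $0\le\phi\le2\pi$. The holonomy is thus conjugate to $e^{\pm2\pi iA}$ by a bounded loop with bounded inverse. Step 3 now gives (iii).

Finally, at $\mu=0$ we have $A=0$. The same calculation shows that $e^c\,\mathcal U(P(x,0))$ and $e^c\,\mathcal U(e^{\hat A}P(0,y))$ are harmonic on the unit disc. The norm of $\mathcal A$ bounds their gradients by $C\|X\|$. As $T\to\infty$, the formula for $Z$ converges to these maps in $C^1$ on each end of fixed length $L$. By (3.3), the remaining energy is at most $C(T^{-1}+e^{-2L})$. This proves (iv). ∎
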